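\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\renewcommand{\H}{\mathbb H}
\newcommand{\G}{\mathbf G}\newcommand{\M}{\mathcal M}\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\vv}{\mathfrak v}
\newcommand{\zz}{\mathfrak z}\newcommand{\ee}{\mathfrak e}\newcommand{\kk}{\mathfrak k}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Trd}{Trd}
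\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Strong convergence and non-uniform lattices]{On the failure of strong convergence for non-uniform lattices of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is purely matricial field if its regular representation is a strong limit of finite-dimensional unitary representations. Magee and de la Salle showed that $\SL_4(\Z)$ lacks this property. Among arithmetic lattices, their theorem reaches only those of $\Q$-rank at least three. We prove that no non-uniform lattice in $\SL_n(\R)$ with $n\geq5$ is purely matricial field, whatever its $\Q$-rank. For $n\geq 6$, the same holds for every irreducible non-uniform lattice of higher rank and type $A_{n-1}$. Some of these lattices have the Haagerup property. The obstruction is a holomorphic modular form of weight $\frac12$.
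\end{abstract}
\maketitle

\section{Introduction and statement of results}

Fix an integer $n\geq5$. All representations below are unitary and nonzero. Apart from the regular representation $\lambda$, they are finite-dimensional. A sequence of representations $\rho_i$ of a group $\Lambda$ \emph{converges strongly} if
$$
\lim_{i\to\infty}\|\rho_i(z)\|=\|\lambda(z)\|\qquad(z\in\C[\Lambda]),
$$
and $\Lambda$ is \emph{purely matricial field} (PMF) if such a sequence exists. Haagerup and Thorbj\o rnsen \cite{HT} proved that free groups are PMF. The same is now known for limit groups \cite{LM}, right-angled Artin groups and hyperbolic $3$-manifold groups \cite{MT}, and further classes \cite{GKMP}. Strong convergence has notable uses in spectral geometry, such as the construction by Hide and Magee \cite{HM} of hyperbolic surfaces with nearly optimal spectral gap. The problem of deciding which groups are PMF is discussed in the surveys \cite{vH,Magee}.

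In the negative direction, Magee and de la Salle \cite{MS} showed that every representation of $\SL_4(\Z)$ has a nonzero vector fixed by $\SL_2(\Z)$. Consequently, no group containing a finite index subgroup of $\SL_4(\Z)$ is PMF. They also raised the question of how this failure is related to property (T). An arithmetic lattice containing such a subgroup has $\Q$-rank at least three. Their theorem therefore does not apply, for instance, to the lattice $\SL_2(\OO)\subset\SL_{2d}(\R)$, where $\OO$ is an order in a central division algebra of degree $d$ over $\Q$ which splits over $\R$.

We settle the problem for non-uniform lattices of type $A_{n-1}$, with no condition on the $\Q$-rank. Let $G$ be a connected semisimple linear Lie group without compact factors and of real rank at least two, whose complexified Lie algebra is a sum of copies of $\mathfrak{sl}_n(\C)$. If $n=5$, assume that no factor of $G$ is locally isomorphic to $\SU(4,1)$. Let $\Lambda\subset G$ be an irreducible non-uniform lattice.

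\begin{theorem}\label{thm:main}
The group $\Lambda$ is not PMF. More precisely, for every $C>0$ there is a finite set $\mathcal Z\subset\C[\Lambda]$ such that each representation $\rho$ of $\Lambda$ satisfies
$$
\|\rho(z)\|>C\|\lambda(z)\|
$$
for some $z\in\mathcal Z$.
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The theorem covers every non-uniform lattice in $\SL_n(\R)$, $\SL_n(\C)$, and $\SU(p,n-p)$ with $2\leq p\leq n-2$.
\item It also covers the lattice $\SU(5,1;\Z[i,\sqrt2])$ in $\SU(5,1)\times\SU(5,1)$, which has the Haagerup property \cite{CCJJV}. Thus a finitely generated linear group can fail to be PMF although none of its infinite subgroups has property (T), even in the relative sense.
\item We make no claim about uniform lattices or about $n\leq4$. We also do not decide whether the reduced $C^*$-algebra of $\Lambda$ is MF, a weaker property which allows approximate representations.
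\end{enumerate}
\end{remarks}

The role of the fixed vectors in \cite{MS} is taken by modular forms. Let $\Delta\subseteq\Gamma(4)$ have finite index in $\SL_2(\Z)$, and let $\nu$ be a unitary multiplier system of weight $\frac12$ on $\Delta$. We say that a representation $(\sigma,V)$ of $\Delta$ \emph{carries a modular form with multiplier $\nu$} if there is a nonzero holomorphic $f:\H\to V$ such that
$$
f(\gamma\tau)=\nu(\gamma)(c\tau+d)^{\frac12}\sigma(\gamma)f(\tau)\qquad\left(\gamma=\sm abcd\in\Delta\right)
$$
and which, at every cusp, has an expansion $\sum_{m\geq0}a_me(m\tau/N)$ for some $N\geq 1$. Here $e(x):=e^{2\pi ix}$, and square roots are principal.

\begin{theorem}\label{thm:forms}
Let $(\rho_i)$ be any sequence of representations of $\Lambda$. Then there are $\Delta$ and $\nu$ as above, and an injective homomorphism $\varphi:\Delta\to\Lambda$, such that $\rho_i\circ\varphi$ carries a modular form with multiplier $\nu$ for infinitely many $i$.
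\end{theorem}

\begin{remark}
That strong convergence excludes non-tempered automorphic spectrum is the principle behind \cite{HM}; see also \cite[Section 3]{Magee}. That the oscillator representation, which underlies weight $\frac12$, is not tempered is classical. Bekka and Heu \cite{BH} studied its restrictions to discrete groups. The main work here is to produce forms of weight $\frac12$ from arbitrary representations of $\Lambda$.
\end{remark}

Section \ref{sec:theta} constructs modular forms from local data. In Section \ref{sec:proj}, a truncated holomorphic projection shows that such forms prevent strong convergence. Section \ref{sec:groups} chooses a copy of $\SL_2$ in the algebraic group attached to $\Lambda$, and Sections \ref{sec:good} and \ref{sec:bad} find the local data on it. Both theorems are proved in Section \ref{sec:proof}.

\section{Theta functions}\label{sec:theta}

Put $T:=\sm1101$ and $J:=\sm0{-1}10$. For $N$ prime to $6$ and $u\in(\Z/N)^\times$, let $W(N,u)$ be the Weil representation of $\SL_2(\Z/N)$ on $\C[\Z/N]$ attached to $ux^2/N$. Thus
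$$
T\ee_x=e\left(\frac{ux^2}N\right)\ee_x,\qquad J\ee_x=\frac{\epsilon}{\sqrt N}\sum_ye\left(\frac{-2uxy}N\right)\ee_y
$$
with $|\epsilon|=1$, and $\diag(a^{-1},a)$ sends $\ee_x$ to $\pm\ee_{ax}$. We use three standard consequences of its construction from the Heisenberg group (see \cite{CMS}).
\begin{itemize}
\item[(W1)] It is a tensor product of representations $W(p^j,u_p)$ over the prime powers $p^j\,\|\,N$.
\item[(W2)] Its tensor product with its dual is the permutation representation on $(\Z/N)^2$.
\item[(W3)] Composing it with conjugation by $g\in\GL_2(\Z/N)$ gives $W(N,u\det g)$.
\end{itemize}

A \emph{torus} in $\SL_2(\Z/p^r)$ is the stabilizer of an invertible symmetric matrix $S$. It is \emph{split} if $-\det S$ is a square.

\begin{lemma}\label{lem:torus}
Let $p\geq5$, and let $A\subset\SL_2(\Z/p^r)$ be a torus. For each character $\chi$ of $A$, with at most one exception, there is $j\leq r$ such that $\chi$ occurs in $W(p^j,u)$ for every unit $u$. If $A$ is split, there is no exception.
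\end{lemma}

\begin{proof}
By (W3) we may conjugate $A$ in $\GL_2(\Z/p^r)$. A split torus may thus be taken diagonal. It then permutes the lines $\C\ee_x$, with $x$ a unit, simply transitively. So all its characters occur in $W(p^r,u)$.

Otherwise we take $S$ diagonal. Let $A_j$ be the image of $A$ modulo $p^j$. It acts on $(\Z/p^j)^2$ as the group of elements of norm one acts on $\mathfrak o/p^j$, where $\mathfrak o$ is the unramified quadratic extension of $\Z_p$. The number of orbits is $1+\sum_{m=1}^j(p^m-p^{m-1})=p^j$. By (W2), the squares of the multiplicities of the characters of $A_j$ in $W(p^j,u)$ add up to its dimension. Hence all multiplicities are at most one.

For $j=1$ we obtain $p$ of the $p+1$ characters of $A_1$. The missing one is independent of $u$, since (W3) may be applied with $g\in\mathfrak o^\times$ of any unit norm.

For $j\geq2$, the kernel $A'$ of $A_j\to A_{j-1}$ has order $p$. Its nontrivial elements have the form $T^{p^{j-1}b}JT^{-p^{j-1}c}J^{-1}$ with $\left(\frac{bc}p\right)=-1$. The trace of such an element is
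$$
p^{-j}\sum_{x\bmod p^j}e\left(\frac{ubx^2}p\right)\sum_{y\bmod p^j}e\left(\frac{-ucy^2}p\right)=-p^{j-1}.
$$
The space fixed by $A'$ therefore has dimension $p^{j-2}$. So $p^j-p^{j-2}$ distinct characters which are nontrivial on $A'$ occur. As $|A_j|=(p+1)p^{j-1}$, these are all such characters.
\end{proof}

The next proposition combines a Weil representation with a theta characteristic. The two ingredients will come from different sets of primes.

\begin{proposition}\label{prop:theta}
Let $M\geq1$ be prime to $6$, and let $L,P$ be positive multiples of $8$ prime to $M$. Let $\sigma_1$ be a representation of $\Gamma(L)$ with a vector $w\neq0$ satisfying
$$
\sigma_1\sm abcd w=e\left(-\frac{Mc}{P^2}\right)w\qquad\text{on }\Gamma':=\Gamma(L)\cap\Gamma_1(P).
$$
Let $\sigma_2$ be a representation of $\SL_2(\Z)$ with a nonzero intertwiner $\iota:W(M,4^{-1})\to\sigma_2$. Then $\sigma_1\otimes\sigma_2$ carries a modular form whose multiplier depends only on $M\bmod4$.
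\end{proposition}

\begin{proof}
The $\C[\Z/2M]$-valued series $\vartheta(\tau,z):=\sum_{m\in\Z}e\big(\frac{m^2\tau}{4M}+mz\big)\ee_m$ satisfies
$$
\vartheta\left(\gamma\tau,\frac z{c\tau+d}\right)=(c\tau+d)^{\frac12}e\left(\frac{Mcz^2}{c\tau+d}\right)\varrho(\gamma)\vartheta(\tau,z),
$$
where $\varrho$ is the Weil representation attached to $x^2/4M$ \cite[\S5]{EZ}. Write $\C[\Z/2M]=\C[\Z/2]\otimes\C[\Z/M]$. The group $\Gamma(4)$ acts on the first factor by scalars $\nu(\gamma)$, which depend only on $M\bmod 4$, and on the second through $W(M,4^{-1})$.

Set $\Theta(\tau):=\vartheta(\tau,\frac1P)$, and consider the right action $\Theta|\gamma:=(c\tau+d)^{-\frac12}\varrho(\gamma)^{-1}\Theta(\gamma\tau)$. Taking $z=(c\tau+d)/P$ gives
\begin{equation}\label{eq:slash}
\Theta|\gamma=\sum_{m\in\Z}e\left(\frac{Mcd}{P^2}+\frac{md}P\right)e\left(\frac\tau{4M}\Big(m+\frac{2Mc}P\Big)^2\right)\ee_m.
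\end{equation}
For $\gamma\in\Gamma_1(P)$, a shift in $m$ yields $\Theta|\gamma=e(-Mc/P^2)\Theta$. Hence
$$
f:=\sum_{\gamma\in\Gamma'\backslash\Gamma(L)}\sigma_1(\gamma)^{-1}w\otimes(1\otimes\iota)(\Theta|\gamma)
$$
is well defined. Its two components with respect to $\C[\Z/2]$ have the required transformation law. By \eqref{eq:slash} they are holomorphic at the cusps. It remains to prove that $f\neq0$.

Fix coset representatives and write $f=\sum_{s\in\Q}\Psi(s)e(s^2\tau/4M)$, where $\Psi(s)$ collects the terms with $m+2Mc/P=s$. The integer $t:=MP/4$ is divisible by $2M$, and $d\equiv1\pmod4$. Therefore $\Psi(s+t)=\zeta\Psi(s)$ with $\zeta:=e(M/4)=\pm i$. If $f=0$, then $\Psi$ is odd, and
$$
\zeta\Psi(s)=\Psi(s+t)=-\Psi(-s-t)=\zeta^{-1}\Psi(s).
$$
This forces $\Psi=0$.

On the other hand, let $s\in\Z$. Only terms with $P\mid c$ contribute to the component of $\Psi(s)$ at $\ee_{s\bmod2}$. This component equals
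$$
\Bigg(\sum_{\gamma:\,P\mid c}e\left(\frac{sd}P-\frac{Mcd}{P^2}\right)\sigma_1(\gamma)^{-1}w\Bigg)\otimes\iota(\ee_{s\bmod M}).
$$
The entries $d$ in the sum are distinct modulo $P$, so the first factor is nonzero for some $s\bmod P$. The second is nonzero for some $s\bmod M$. Since $(M,P)=1$, we conclude that $\Psi\neq0$.
\end{proof}

\section{Holomorphic projection}\label{sec:proj}

In weight $\frac12$, the integral which defines holomorphic projection does not converge. A weighted version over a disc still reproduces holomorphic functions. We verify this by the Cayley transform and Cauchy's formula, as is done for the full projection in \cite[Section 3]{BKZ}, following Klingen.

Let $d\mu:=y^{-2}dx\,dy$, let $\mathcal D_R(\tau)$ be the hyperbolic disc of radius $R$ about $\tau$, and set
$$
\kappa(\tau,w):=\left(\frac{w-\overline\tau}{i|w-\overline\tau|}\right)^{\frac12},\qquad c_R:=\frac{16\pi}3\left(\cosh\left(\tfrac R2\right)^{\frac32}-1\right).
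$$

\begin{lemma}\label{lem:reproduce}
If $f$ is holomorphic on $\H$ and $\Phi(w):=\im(w)^{\frac14}f(w)$, then
$$
\int_{\mathcal D_R(\tau)}\kappa(\tau,w)\Phi(w)\,d\mu(w)=c_R\Phi(\tau).
$$
\end{lemma}

\begin{proof}
If $t$ is the distance from $\tau$ to $w$, then $|w-\overline\tau|^2=4\im(\tau)\im(w)\cosh(t/2)^2$. The integrand is thus
$$
\cosh(t/2)^{-\frac12}(4\im\tau)^{-\frac14}\left(\frac{w-\overline\tau}i\right)^{\frac12}f(w).
$$
Apart from the first factor, this is holomorphic in $\frac{w-\tau}{w-\overline\tau}$ and equals $\Phi(\tau)$ at the origin. Its mean over the circle of radius $t$ is therefore $\cosh(t/2)^{-\frac12}\Phi(\tau)$. Now integrate against $2\pi\sinh t\,dt$.
\end{proof}

The constant $c_R$ grows like $e^{3R/4}$, while integration over discs has norm $O(Re^{R/2})$ on $L^2(\H)$. We transfer this discrepancy to the group algebra.

\begin{proposition}\label{prop:obstruction}
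Fix $\Delta$ and $\nu$, and let $(\sigma_i)$ be a sequence of representations of $\Delta$, each carrying a modular form with multiplier $\nu$. Then for every $C>0$ there is $z\in\C[\Delta]$ with $\limsup_i\|\sigma_i(z)\|>C\|\lambda(z)\|$.
\end{proposition}

\begin{proof}
Choose a fundamental domain $\mathcal F$ for $\Delta$ consisting of a relatively compact set and, for each cusp, an $\SL_2(\Z)$-translate of a strip $\{y>1\}$ of the width of that cusp. Let $\mathcal K$ be obtained by removing the parts $y>2$ of these strips.

Let $f$ be a form carried by $\sigma$, and put $\Phi:=y^{\frac14}f$. At each cusp, Parseval's identity shows that the mean of $\|f\|^2$ on a horizontal line is non-increasing in $y$. Since $\int_2^\infty y^{-3/2}dy<3\int_1^2y^{-3/2}dy$, we have
\begin{equation}\label{eq:mass}
\int_{\mathcal F}\|\Phi\|^2d\mu\leq4\int_{\mathcal K}\|\Phi\|^2d\mu.
\end{equation}

For $R\geq1$ and $\tau\in\mathcal K$, define
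$$
b_{\tau,w}:=\sum_{\substack{\gamma\in\Delta\\ \gamma w\in\mathcal D_R(\tau)}}\kappa(\tau,\gamma w)\,\nu(\gamma)\left(\frac{cw+d}{|cw+d|}\right)^{\frac12}\gamma,\qquad z_\tau:=\int_{\mathcal F}b_{\tau,w}b_{\tau,w}^*\,d\mu(w).
$$
These elements of $\C[\Delta]$ do not depend on $\sigma$. For fixed $R$, the $z_\tau$ have bounded coefficients and are supported in one finite set. Folding the integral in Lemma \ref{lem:reproduce} gives
$$
c_R\Phi(\tau)=\int_{\mathcal F}\sigma(b_{\tau,w})\Phi(w)\,d\mu(w).
$$
Pairing with a unit vector and using the Cauchy--Schwarz inequality, we find that
$$
c_R^2\|\Phi(\tau)\|^2\leq\|\sigma(z_\tau)\|\int_{\mathcal F}\|\Phi\|^2d\mu.
$$
Integration over $\mathcal K$ and \eqref{eq:mass} now yield
\begin{equation}\label{eq:lower}
c_R^2\leq4\int_{\mathcal K}\|\sigma(z_\tau)\|\,d\mu(\tau).
\end{equation}

We next bound $\lambda(z_\tau)$. Let $\mathcal A_R$ be the operator on $L^2(\H)$ given by integration over discs of radius $R$. The positive function $y^{\frac12}$ is an eigenfunction of its kernel. Schur's test gives
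$$
\|\mathcal A_R\|\leq\int_{\mathcal D_R(i)}y^{\frac12}d\mu\leq4R\sqrt{2\cosh R},
$$
because $x^2\leq2y\cosh R$ and $|\log y|\leq R$ on $\mathcal D_R(i)$. Choose $0<\varepsilon\leq1$ so that, for each $\tau\in\mathcal K$, the discs $\mathcal D_\varepsilon(\gamma\tau)$ are disjoint. For $\beta\in\ell^2(\Delta)$, unfolding shows that
\begin{align*}
\langle\lambda(z_\tau)\beta,\beta\rangle&\leq\Big\|\sum_\gamma|\beta(\gamma)|\mathbf 1_{\mathcal D_R(\gamma^{-1}\tau)}\Big\|_{L^2(\H)}^2\\
&\ll\Big\|\mathcal A_{R+1}\sum_\gamma|\beta(\gamma)|\mathbf 1_{\mathcal D_\varepsilon(\gamma^{-1}\tau)}\Big\|_{L^2(\H)}^2\ll R^2e^R\|\beta\|^2.
\end{align*}
The implied constants depend only on $\Delta$.

If the proposition failed for $C$, then \eqref{eq:lower} and Fatou's lemma would give $c_R^2\ll CR^2e^R$ for all $R\geq1$. This is impossible, since $c_R^2\asymp e^{3R/2}$.
\end{proof}

\section{Arithmetic lattices and a copy of $\SL_2$}\label{sec:groups}

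We use the following results about $\Lambda$.
\begin{itemize}
\item[(A1)] There are a number field $k$ and a simply connected $k$-isotropic group $\G$ of type $A_{n-1}$ such that $\G(k\otimes\R)$ is locally isomorphic to $G$, and a finite index subgroup of $\Lambda$ is isomorphic to an arithmetic subgroup $\Gamma_0\subset\G(k)$ (arithmeticity \cite{Margulis}).
\item[(A2)] Every finite-dimensional unitary representation of $\Gamma_0$ has finite image (superrigidity \cite{Margulis}, as $\G(k\otimes\R)$ has no compact factor).
\item[(A3)] The group $\G(k)$ is dense in $\G(\mathbb A_{k,f})$ (strong approximation \cite{PR}).
\item[(A4)] The map from the profinite completion of $\Gamma_0$ to $\G(\mathbb A_{k,f})$ has finite kernel (the congruence subgroup property for isotropic groups of higher rank \cite{R1,R2}).
\end{itemize}

By \cite[\S2.3]{PR}, there are two possibilities for $\G$. In the first, $\G=\SL(\M)$ for a vector space $\M$ of dimension at least two over a central division $k$-algebra $D$. In the second, $\G=\SU(\M)$ for a nondegenerate isotropic skew-Hermitian space $\M$ over a division algebra $D$ with an involution $*$ of the second kind. The center $E$ of $D$ is then quadratic over $k$.

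We define a $k$-homomorphism $\phi:\SL_2\to\G$. In the first three cases below we write $\M=(k^2\otimes_kU)\oplus U_0$ and let $\SL_2$ act on $k^2$. In the unitary cases the sum is orthogonal, and the form on the first summand is $\det\otimes h_U$ with $h_U$ Hermitian.
\begin{itemize}
\item[(a)] If $\G=\SL(\M)$, take $U=D$ when $D\neq k$, and $U=k^2$ when $D=k$.
\item[(b)] If $\G=\SU(\M)$, $D=E$, and the Witt index is at least two, take $U$ to be a hyperbolic plane.
\item[(c)] If $\G=\SU(\M)$ and $D\neq E$, take $U=D$ and $h_U(y,y')=y^*uy'$ with $u=u^*\in D^\times$. For every such $u$ the space $k^2\otimes U$ is a hyperbolic plane, so $U_0$ does not depend on $u$.
\item[(d)] If $\G=\SU(\M)$, $D=E$, and the Witt index is one, write $\M=(\mathfrak{sl}_2(k)\otimes_kU)\perp U_0$. Here $\mathfrak{sl}_2$ has its trace form and $U$ is a skew-Hermitian line. Let $\SL_2$ act by the adjoint representation.
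\end{itemize}
In case (d) we have $n\geq6$. Indeed, for $n=5$ our assumption on $G$ and the Hasse--Minkowski theorem show that the complement of a hyperbolic plane is isotropic.

In case (c) we still have to choose $u$. Let $v$ be a finite place of $k$ which is not split in $E$. Then $D$ splits over $E_v$, and Morita equivalence turns $U$ and $U_0$ into spaces over $E_v$ of dimensions $\deg D$ and $n-2\deg D$. If $\deg D\geq3$, the first is isotropic. If $\deg D=2$, the second has dimension at least two, so it is isotropic at all but finitely many such $v$. By weak approximation in the $k$-vector space of symmetric elements, we choose $u$ so that $U$ is isotropic at the exceptions.

Each finite place $v$, with $F:=k_v$, is now of one of three types. Cases (a)--(c) give Types I and II, and case (d) gives Type III.

\smallskip
\noindent\emph{Type I.} The group $\G(F)$ is the special linear group of a space $(F^2\otimes_FU)\oplus U_0$ over a central division $F$-algebra $D_v$. Over $\overline F$, the $n$-dimensional representation $\phi$ is a sum of $d\geq2$ standard representations and $n-2d$ trivial ones.

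\smallskip
\noindent\emph{Type II.} The group $\G(F)$ is the special unitary group of an $n$-dimensional space $(F^2\otimes_FU)\perp U_0$ over the field $E_v$. Here $\dim U=d\geq2$, and $U$ or $U_0$ is isotropic.

\smallskip
\noindent\emph{Type III.} The Lie algebra of $\G(F)$ contains a Heisenberg algebra $\vv_1\oplus\vv_2\oplus\zz$ of nilpotent elements. Its center $\zz$ is a line fixed by $\phi$. The subspaces $\vv_1,\vv_2$ are abelian, are copies of the adjoint representation under $\phi$, and are dual to each other under the bracket.

\smallskip
To justify the last description, suppose that $E_v$ is a field and $U_0$ has an isotropic line. The nilradical of the stabilizer of this line is a Heisenberg algebra. It contains $U_0^\perp$ as a $\phi$-stable subspace, on which the bracket is a nonzero multiple of $\Tr_{E_v/F}$ of the skew-Hermitian form. In case (d) such a line exists, since $\dim U_0\geq3$. If instead $v$ splits, use the spaces $\Hom(Fb_2,\mathfrak{sl}_2)$, $\Hom(\mathfrak{sl}_2,Fb_1)$, and $\Hom(Fb_2,Fb_1)$ for two basis vectors $b_1,b_2$ of $U_0$.

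We need coordinates in Type II when $U$ is isotropic. Fix $\omega\in E_v^\times$ with $\overline\omega=-\omega$, and multiply the form by $\omega$ to make it Hermitian. A hyperbolic plane in $U$ gives a basis, with blocks of sizes $2$, $n-4$, and $2$, in which the Gram matrix and $\phi(g)$ are
$$
\begin{pmatrix}0&0&I\\0&Q&0\\I&0&0\end{pmatrix}\qquad\text{and}\qquad\diag\left(g,\phi'(g),{}^tg^{-1}\right).
$$
Here $Q$ is diagonal, and $\phi'$ is a sum of $d-2$ standard representations and $n-2d$ trivial ones. With $Y^\dagger:=Q^{-1}Y^*$, the Lie algebra contains the matrices
\begin{equation}\label{eq:nil}
\begin{pmatrix}0&Y&Z\\0&0&-Y^\dagger\\0&0&0\end{pmatrix}\qquad(Z^*=-Z).
\end{equation}
We abbreviate such a matrix to $Y+Z$. The elements $Z$ are central among these matrices, and $[Y,Y']=Y'Y^\dagger-YY'^\dagger$.

Linear forms in $Z$ are given by Hermitian $2\times 2$ matrices $\xi$ through $\langle\xi,Z\rangle:=\tr(\xi Z)/\omega$. Block diagonal elements of $\G(F)$ realize all substitutions $\xi\mapsto g^*\xi g$ with $g\in\GL_2(E_v)$, because the middle block can correct the determinant. Write $\xi=S+\omega tJ$ with $S$ symmetric over $F$ and $t\in F$. We call $S$ the \emph{real part} of $\xi$. An element of $\SL_2(F)$ fixes $\xi$ exactly when it fixes $S$.

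\begin{lemma}\label{lem:scalar}
Let $\xi\neq0$, and let $a,a'$ be square matrices of sizes $2$ and $n-4$. Suppose that $\langle\xi,[aY-Ya',Y']\rangle=0$ for all $Y,Y'$. Then $a'$ is a scalar, and this scalar is an eigenvalue of $a$. The same holds over a quadratic extension of finite fields of odd characteristic.
\end{lemma}

\begin{proof}
We have $\langle\xi,[Y_1,Y']\rangle=-\Tr_{E_v/F}\big(\tr(\xi Y_1Y'^\dagger)/\omega\big)$. The hypothesis therefore says that $\xi aY=\xi Ya'$ for all $Y$. Take $Y=xy$, where $x$ is a column with $\xi x\neq0$ and $y$ is any row. It follows that $a'$ is a scalar $\alpha$. Then $\xi(a-\alpha)=0$, so $a-\alpha$ is singular.
\end{proof}

Finally, choose a finite set $\Sigma$ of rational primes which contains all $p\leq n$ and all primes ramified in $k$ or $E$. We take it so large that, for $v\mid p\notin\Sigma$, the descriptions above hold over $\OO_v$. Thus the algebras are split, $K_v:=\G(\OO_v)$ is the special linear or special unitary group of a lattice, the decompositions are integral, and the forms and pairings are unimodular. In Type II the lattice $U$ then splits off a hyperbolic plane, and we take $\omega$ to be a unit. Put $K_p:=\prod_{v\mid p}K_v$.

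By (A4), some open subgroup of the profinite completion of $\Gamma_0$ embeds in $\G(\mathbb A_{k,f})$. By (A3), its image is open. After shrinking it and enlarging $\Sigma$, we obtain a finite index subgroup $\Gamma\subseteq\Gamma_0$ whose profinite completion is
$$
K:=\prod_pK_p.
$$
For $p\in\Sigma$ we may take $K_p=\exp\kk_p$, where $\kk_p$ is a $\Z_p$-lattice in the Lie algebra of $\G(k\otimes\Q_p)$ with $[\kk_p,\kk_p]\subseteq p^2\kk_p$.

\section{Weil representations at the good primes}\label{sec:good}

As in \cite{MS}, we restrict to an abelian unipotent subgroup and look at the orbit of a character. In our situation the stabilizer of the character lies in a torus, so Lemma \ref{lem:torus} applies.

\begin{proposition}\label{prop:good}
Let $p\notin\Sigma$, and let $\pi$ be a continuous representation of $K_p$. Then there is $j\geq0$ such that
$$
\Hom_{\SL_2(\Z_p)}\left(W(p^j,u),\pi\circ\phi\right)\neq0\qquad\text{for all }u\in\Z_p^\times.
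$$
If $\pi$ is trivial, one may take $j=0$.
\end{proposition}

\begin{proof}
Suppose that $\pi$ is nontrivial. Let $r\geq1$ be minimal such that $\pi$ is trivial on the principal congruence subgroup $K_p(p^r)$. Choose $v\mid p$ for which $\pi$ is nontrivial on $K_v(p^{r-1})$. Note that $\pi\circ\phi$ factors through $H:=\SL_2(\Z/p^r)$.

In each type we specify an abelian unipotent subgroup $V\subset K_v$ which is normalized by $\phi$. It is a free $\OO_v$-module, and the characters of $V/p^rV$ are indexed by vectors $\xi$ of the dual module modulo $p^r$. Let $\pi_\xi$ be the corresponding eigenspace.

The conjugates of $p^{r-1}V$ generate $K_v(p^{r-1})/K_v(p^r)$. For $r=1$ this holds because the quotient is quasisimple. For $r\geq2$ the quotient is the adjoint module over the residue field, which is irreducible as $p>n$. Hence $\pi_\xi\neq0$ for some $\xi\not\equiv0\pmod p$. We may move $\xi$ by the normalizer of $V$.

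Suppose that the stabilizer $H_\xi$ lies in a torus $A$, and put $\mathcal W:=\bigoplus_{a\in A/H_\xi}\pi_{a\xi}$. Then $\pi\circ\phi$ contains $\Ind_A^H\mathcal W$. By Frobenius reciprocity and Lemma \ref{lem:torus}, we are done if $A$ is split or if $A$ does not act on $\mathcal W$ by scalars.

\emph{Type I.} Let $V\cong M_2(\OO_v)$ be the off-diagonal block between two standard summands of $\phi$. The group $H$ acts on $\xi\in M_2(\OO_v/p^r)$ by conjugation. Block diagonal elements of $K_v$ multiply $\xi$ on either side by arbitrary invertible matrices, since $n\geq5$. We may thus take $\xi=\diag(1,\delta)$ with $\delta\not\equiv1\pmod p$. Then $H_\xi$ is the diagonal torus, which is split.

\emph{Type II.} Let $V$ consist of the elements $\exp Z$ in \eqref{eq:nil}. We may take $\xi=\diag(1,\delta)$. If $\delta$ is not a unit, replace $\xi$ by $g^*\xi g$ with $g=\sm1\omega01$. In either case, the real part of $\xi$ is $\diag(1,s)$ with $s$ a unit. Choose a $\Z_p$-linear map $\ell:\OO_v\to\Z_p$ for which $\ell(1)$ and $\ell(s)$ are units. Then $H_\xi$ lies in the torus $A$ fixing $\diag(\ell(1),\ell(s))$.

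Assume that $A$ acts on $\mathcal W$ by scalars, so that $\mathcal W=\pi_\xi$. Choose $a\in\SL_2(\Z_p)$ lifting an element of $A$, with $a\not\equiv\pm I\pmod p$. The elements $\exp Y$ centralize $V$, so they preserve $\pi_\xi$. Their commutators with $\phi(a)$ act trivially on $\pi_\xi$. Taking a further commutator with $\exp Y'$ gives
$$
\langle\xi,[aY-Y\phi'(a),Y']\rangle\equiv0\pmod{p^r}\qquad\text{for all }Y,Y'.
$$
By Lemma \ref{lem:scalar}, the reduction of $\phi'(a)$ is a scalar and is an eigenvalue of the reduction of $a$. But the latter has two distinct eigenvalues, neither equal to $1$. If $d=2$, then $\phi'(a)=I$, and if $d\geq3$, then $\phi'(a)$ has $a$ as a summand. Both cases are contradictory.

\emph{Type III.} Let $V$ be the group of integral points of $\exp(\vv_1\oplus\zz)$. The generation argument above also applies to $\exp\zz$, so we may assume that $\xi|_\zz$ is a unit. Conjugation by $\exp\vv_2$ then translates $\xi|_{\vv_1}$ arbitrarily. Identify the dual of $\vv_1$ with $\mathfrak{sl}_2$ and arrange that $\xi|_{\vv_1}=\diag(1,-1)$. Again $H_\xi$ is the diagonal torus.
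\end{proof}

\section{Coadjoint orbits at the remaining primes}\label{sec:bad}

At a prime in $\Sigma$, the image of $\phi$ need not normalize any nontrivial unipotent subgroup. We use the orbit method instead. Let $\psi_p$ be the character of $\Q_p/\Z_p$ which agrees with $e$ on $\Z[\frac1p]$. The following formula is due to Howe \cite{Howe} for odd $p$. For $p=2$, see \cite{BS,JZ}.

\begin{theorem}[Kirillov's character formula]\label{thm:kirillov}
Let $p\in\Sigma$, and let $\pi$ be an irreducible continuous representation of $K_p=\exp\kk_p$. There is a $\Z_p$-linear form $X:\kk_p\to\Q_p$ such that, with $dg$ the Haar probability measure,
$$
\tr\pi(\exp Y)=\dim\pi\int_{K_p}\psi_p\big(X(\Ad(g)Y)\big)\,dg\qquad(Y\in2\kk_p).
$$
\end{theorem}

We call $X$ a \emph{parameter} of $\pi$, extend it $\Q_p$-linearly, and write $X^g:=X\circ\Ad(g)$. Our aim is to make the restriction of a parameter to $\mathfrak{sl}_2$ nilpotent, of a prescribed square class, by a conjugation which stays in a compact set.

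Fix a finite place $v$. Let $\g$ be the Lie algebra of $\G(F)$, and identify $\h:=\mathfrak{sl}_2(F)$ with its image in $\g$. Let $\mathsf e,\mathsf h,\mathsf f$ be its usual basis. For $x\in F^2$, define $N_x\in\h^*$ by
$$
N_x(a):=\det(x,ax).
$$
In particular, $N_{(t,0)}(a)=t^2a_{21}$. A sequence is called \emph{bounded} if it is relatively compact.

\begin{lemma}\label{lem:orbit}
Let $c\in F^\times$, and let $(X_i)$ be any sequence in $\g^*$. After passing to a subsequence, there are a bounded sequence $g_i\in\G(F)$ and vectors $x_i\in F^2$ such that $X_i^{g_i}|_\h=cN_{x_i}$.
\end{lemma}

\begin{proof}
We discard finitely many terms whenever necessary. The claim is trivial if $X_i=0$ infinitely often, and it is unchanged when the $X_i$ are multiplied by nonzero squares. We may therefore assume that $X_i\to X\neq0$. We may also conjugate the whole sequence by a fixed element. As $\g$ is irreducible under $\G(F)$, this allows us to assume that $X$ is nonzero on any one given nonzero subspace.

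We use the following observation.
\begin{itemize}
\item[$(*)$] If quadratic polynomials $q_i$ in four variables over $F$ converge to a polynomial with nondegenerate quadratic part $q$, then the $q_i$ have a bounded sequence of zeros.
\end{itemize}
Indeed, bounded affine substitutions turn $q_i$ into $q-b_i$ with $b_i$ bounded. The form $q$ represents each of the finitely many square classes of $F$, and scaling these representations gives the zeros.

\emph{Type I, when the dimension over $D_v$ exceeds two.} Write the space as a $\phi$-stable sum $\M_1\oplus\M_2$ with $\M_1=F^2\otimes D_v$. Put $\vv:=\Hom_{D_v}(\M_2,\M_1)$, and assume that $\xi:=X|_\vv\neq0$. We claim that some conjugate of $\xi$ under $\SL(\M_1)\times\SL(\M_2)$ has zero stabilizer in $\h$.

This is a Zariski open condition, so it may be checked over $\overline F$. There $\xi$ lies in $\Hom(R_1,R_2)$, where $\overline F^n=R_1\oplus R_2$. The closure of the cone over its orbit contains all maps of rank one. It suffices to find lines in $R_1^*$ and $R_2$ which are not both preserved by any nonzero element of $\mathfrak{sl}_2$. Let $\varepsilon_1,\varepsilon_2$ be the basis of the standard representation. If one of the two modules has two standard summands, take the line through $(\varepsilon_1,\varepsilon_2)$ in it. Otherwise each has exactly one, and $R_2$ also has a trivial summand because $n\geq5$. Then take the lines through $\varepsilon_2$ and $(\varepsilon_1,1)$. This proves the claim, and we replace $\xi$ by such a conjugate.

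For $Z\in\vv$ and $a\in\h$ we have
\begin{equation}\label{eq:linear}
X_i^{\exp Z}(a)=X_i(a)+X_i([Z,a]).
\end{equation}
The last term defines linear maps $\vv\to\h^*$ which converge to a surjective map. Hence $X_i^{\exp Z_i}|_\h=0$ for a bounded sequence $Z_i$, and we take $x_i=0$.

\emph{Type I, when $\G(F)=\SL_2(D_v)$.} Here $D_v$ has degree $d=n/2\geq3$. Represent $X$ through the reduced trace by a matrix $\sm\alpha\beta\gamma\delta$ with $\gamma\neq0$. Conjugation by $\diag(b,b^{-1})$ replaces $X(\mathsf e)=\Trd\gamma$ by $\Trd(\gamma b^2)$. This quadratic form in $d^2\geq9$ variables has a zero $b\neq0$, which is invertible. So we may assume that $\Trd\gamma=0$.

For $g=\sm1y01$ we then have $X^g(\mathsf e)=0$ and
$$
X^g(\mathsf h)=X(\mathsf h)-2\Trd(\gamma y),\qquad X^g(\mathsf f)=\Trd(\beta+\alpha y-y\delta)-\Trd(\gamma y^2).
$$
The radical of the form $\Trd(\gamma y^2)$ is $\{y:\gamma y=-y\gamma\}$. For odd $d$ it is zero, as one sees by taking reduced norms. In general its dimension is at most that of the centralizer of the noncentral element $\gamma$, hence at most $d^2/2$. The form thus has rank at least $8$, and rank at least $6$ on any hyperplane. Consequently $X^g(\mathsf f)$ takes every value on the affine hyperplane $X^g(\mathsf h)=0$. We may therefore assume that $X|_\h=cN_{(1,0)}$.

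The stabilizer of $X|_\h$ in $\h$ is $F\mathsf e$, and $\mathsf e$ does not stabilize $X$ because $\gamma\neq0$. So $g\mapsto X^g|_\h$ is a submersion at $1$. The implicit function theorem gives $g_i\to1$ with $X_i^{g_i}|_\h=cN_{(1,0)}$.

\emph{Type II, with $U$ isotropic.} In the notation of \eqref{eq:nil}, write $X_i(Z)=\langle\xi_i,Z\rangle$ and assume that $\xi_i\to\xi\neq0$. Diagonalizing $\xi$, and applying $\sm1\omega01$ if it has rank one, we arrange that its real part $S$ is invertible. Let $S_i$ be the real part of $\xi_i$. The stabilizer of $\xi_i$ in $\h$ is spanned by $a_i:=JS_i$, and $a_i\to a:=JS$. The eigenvalues of $a$ are distinct and nonzero. We have
$$
X_i^{\exp Y}(a_i)=X_i(a_i)+X_i([Y,a_i])+\tfrac12\langle\xi_i,[Y,[Y,a_i]]\rangle.
$$
The bilinear form $\langle\xi,[Y',[Y,a]]\rangle$ is symmetric, by the Jacobi identity and the fact that $a$ stabilizes $\xi$. It is nonzero by Lemma \ref{lem:scalar}, since $d\phi'(a)$ is zero or has $a$ as a summand. Choose $Y_0$ at which the associated quadratic form does not vanish. On $E_vY_0$ this form is a nonzero multiple of the norm form. Thus $(*)$ applies to
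$$
(t,x)\longmapsto X_i^{\exp(tY_0)}(a_i)-cN_x(a_i)\qquad\left(t\in E_v,\ x\in F^2\right).
$$
After a bounded conjugation, which leaves $\xi_i$ unchanged, the bounded forms $X_i|_\h-cN_{x_i}$ vanish at $a_i$. The maps $Z\mapsto\langle\xi_i,[Z,\cdot\,]\rangle$ have image $a_i^\perp\subset\h^*$, and they converge to a map of rank two. We finish by \eqref{eq:linear}.

\emph{Type II, with $U$ anisotropic.} Here $d=2$ and $U_0$ is isotropic. Use the Heisenberg algebra attached to an isotropic line in $U_0$, and assume that $X$ is nonzero on its center. The bracket on $F^2\otimes U$ is a multiple of $\det\otimes(\,,)$, where $(\,,):=\Tr_{E_v/F}h_U$ is a nondegenerate form in four variables. After a convergent sequence of conjugations from this Heisenberg group, $X_i$ vanishes on $F^2\otimes U$. Completing the square by bounded elements of $\SL_2(F)$, we also arrange that $X_i|_\h=\alpha_iN_{\varepsilon_1}+\beta_iN_{\varepsilon_2}$. We may assume that $\alpha_i$ and $\beta_i$ converge.

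For $Y=\varepsilon_1\otimes y_1+\varepsilon_2\otimes y_2$ with $(y_1,y_2)=0$, we obtain
$$
X_i^{\exp Y}|_\h=\big(\alpha_i+\eta_i(y_1,y_1)\big)N_{\varepsilon_1}+\big(\beta_i+\eta_i(y_2,y_2)\big)N_{\varepsilon_2},
$$
where $\eta_i$ has a nonzero limit. Along a subsequence, $\alpha_i/\eta_i$ is zero or lies in a fixed square class. The first coefficient then vanishes for bounded $y_1$ on a fixed nonisotropic line. By $(*)$, the second equals $ct_i^2$ for some $t_i$ and some bounded $y_2$ orthogonal to that line. Take $x_i=t_i\varepsilon_2$.

\emph{Type III.} Assume that $X|_\zz\neq0$. After a convergent sequence of conjugations from $\exp\vv_2$, the restriction $X_i|_{\vv_1}$ is the fixed form corresponding to $\mathsf h$. Choose bounded $x_i$ with $cN_{x_i}(\mathsf h)=X_i(\mathsf h)$, which is possible because $N_{(s,t)}(\mathsf h)=-2st$. For $Z\in\vv_1$, the last term of \eqref{eq:linear} runs through $\mathsf h^\perp$ independently of $i$. This completes the proof.
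\end{proof}

We now combine the places above $p$.

\begin{proposition}\label{prop:bad}
Let $c\in\Q_p^\times$, and let $X_i$ be $\Q_p$-linear forms on the Lie algebra of $\G(k\otimes\Q_p)$. After passing to a subsequence, there are a bounded sequence $g_i\in\G(k\otimes\Q_p)$ and numbers $t_i\in\Q_p$ such that
$$
X_i^{g_i}(d\phi(a))=ct_i^2a_{21}\qquad(a\in\mathfrak{sl}_2(\Q_p)).
$$
\end{proposition}

\begin{proof}
Write $X_i=\sum_{v\mid p}\Tr_{k_v/\Q_p}\circ X_{i,v}$ with $X_{i,v}$ linear over $k_v$. Apply Lemma \ref{lem:orbit} at each $v$ with the constant $c/[k_v:\Q_p]$. Bounded elements of $\SL_2(k_v)$ move the resulting vectors to $(t_{i,v},0)$ with $t_{i,v}\in p^\Z\cup\{0\}$. For each $i$, keep one $t_{i,v}$ of largest $p$-adic absolute value, and multiply the others by $p^2$ through a further diagonal conjugation. Then $\sum_vt_{i,v}^2$ is a square in $\Q_p$, since every element of $1+p^4\Z_p$ is a square.
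\end{proof}

\section{Modular forms and the failure of strong convergence}\label{sec:proof}

We first assemble the local results.

\begin{proof}[Proof of Theorem \ref{thm:forms}]
By (A2), the restriction $\rho_i|_\Gamma$ extends continuously to $K$. Choose an irreducible constituent $\pi_i=\bigotimes_p\pi_{i,p}$. Almost all of its factors are trivial. For $p\notin\Sigma$, let $j_{i,p}$ be given by Proposition \ref{prop:good}, with $j_{i,p}=0$ for the trivial factors. Set
$$
M_i:=\prod_{p\notin\Sigma}p^{j_{i,p}}.
$$
Pass to a subsequence on which $M_i$ is constant modulo $8\prod_{p\in\Sigma}p$. Then there is an integer $c$ with $-M_i\in c\,(\Z_p^\times)^2$ for all $i$ and all $p\in\Sigma$.

For $p\in\Sigma$, let $X_{i,p}$ be a parameter of $\pi_{i,p}$. Proposition \ref{prop:bad} provides $g_{i,p}$ and $t_{i,p}$ along a common subsequence. Put
$$
m_{i,p}:=\max\left(3,-\operatorname{ord}_pt_{i,p}\right),\qquad P_i:=\prod_{p\in\Sigma}p^{m_{i,p}}.
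$$
Multiplying $g_{i,p}$ on the right by the image of a diagonal element of $\SL_2(\Z_p)$ changes $t_{i,p}$ by an arbitrary unit. We may thus arrange that
\begin{equation}\label{eq:match}
ct_{i,p}^2\equiv-\frac{M_i}{P_i^2}\pmod{p^{-6}\Z_p}.
\end{equation}
Indeed, if $m_{i,p}>3$, the quotient of the two sides is the square of a unit. Otherwise both sides lie in $p^{-6}\Z_p$.

Since the $g_{i,p}$ are bounded, we may assume that the cosets $K_pg_{i,p}$ do not depend on $i$. By (A3), there is $g\in\G(k)$ which lies in these cosets for $p\in\Sigma$ and in $K_p$ for $p\notin\Sigma$. Set $\varphi:=g\phi g^{-1}$. Choose $l\geq6$ with $d\varphi(p^l\mathfrak{sl}_2(\Z_p))\subseteq2\kk_p$ for all $p\in\Sigma$, and put $L:=\prod_{p\in\Sigma}p^l$. Then $\varphi(\Gamma(L))\subset K$, and neither $\varphi$ nor $L$ depends on $i$.

Fix $i$ and $p\in\Sigma$, and write $m:=m_{i,p}$. Consider
\begin{align*}
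B_p&:=\left\{\gamma\in\SL_2(\Z_p):\gamma\equiv I\bmod p^l,\ \gamma\equiv\sm1*01\bmod p^m\right\},\\
\mathfrak b_p&:=\left\{Y\in p^l\mathfrak{sl}_2(\Z_p):Y_{11},Y_{21}\in p^m\Z_p\right\}.
\end{align*}
The exponential is an isometry on $p^l\mathfrak{sl}_2(\Z_p)$. It maps $\mathfrak b_p$ onto $B_p$ and preserves Haar measure. The function $\chi_p(\gamma):=\psi_p(-M_i\gamma_{21}/P_i^2)$ is a character of $B_p$. For $Y\in\mathfrak b_p$ we have $Y^2=\delta I$ with $\delta\in p^{l+m}\Z_p$, so
$$
(\exp Y)_{21}=Y_{21}\sum_{j\geq0}\frac{\delta^j}{(2j+1)!}\equiv Y_{21}\pmod{p^{2m}}.
$$
Together with \eqref{eq:match}, this shows that the identity
\begin{equation}\label{eq:character}
\chi_p(\exp Y)=\psi_p\big(X_{i,p}^{h}(d\varphi(Y))\big)\qquad(Y\in\mathfrak b_p)
\end{equation}
holds for $h=g_{i,p}g^{-1}\in K_p$. By Theorem \ref{thm:kirillov} and orthogonality on $\mathfrak b_p$, the multiplicity of $\chi_p$ in $\pi_{i,p}\circ\varphi$ is $\dim\pi_{i,p}$ times the measure of the set of $h\in K_p$ satisfying \eqref{eq:character}. This set is open and nonempty, so $\chi_p$ occurs.

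On $\Gamma(L)\cap\Gamma_1(P_i)$, the product of the $\chi_p$ is $\gamma\mapsto e(-M_i\gamma_{21}/P_i^2)$. Hence $\sigma_1:=\bigotimes_{p\in\Sigma}\pi_{i,p}\circ\varphi$ satisfies the first hypothesis of Proposition \ref{prop:theta}. For $p\notin\Sigma$ we have $\pi_{i,p}\circ\varphi\cong\pi_{i,p}\circ\phi$. By (W1) and Proposition \ref{prop:good}, the representation $\sigma_2:=\bigotimes_{p\notin\Sigma}\pi_{i,p}\circ\varphi$ satisfies the second.

It follows that $\pi_i\circ\varphi$ carries a modular form on $\Gamma(L)$. Its multiplier is independent of $i$, because $M_i\bmod4$ is constant. Finally, set $\Delta:=\Gamma(L)\cap\varphi^{-1}(\Gamma)$. This subgroup has finite index, since $\Gamma$ has finite index in $\G(k)\cap K$. The map $\varphi$ is injective on $\Delta$, since its kernel lies in $\{\pm I\}$. On $\Delta$, the representation $\pi_i\circ\varphi$ is contained in $\rho_i\circ\varphi$.
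\end{proof}

The main theorem now follows from Section \ref{sec:proj}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that no finite set $\mathcal Z$ works for some $C$. Exhaust the countable set $\Q(\sqrt{-1})[\Lambda]$ by finite subsets. We obtain representations $\rho_i$ with
$$
\limsup_{i\to\infty}\|\rho_i(z)\|\leq C\|\lambda(z)\|
$$
for all $z$ in this set. By approximation in the $\ell^1$-norm, the inequality holds for all $z\in\C[\Lambda]$.

Take $\Delta$, $\nu$, $\varphi$, and a subsequence from Theorem \ref{thm:forms}. The regular representation of $\Lambda$ restricts under $\varphi$ to a multiple of that of $\Delta$. The same inequality therefore holds for the representations $\rho_i\circ\varphi$ of $\Delta$. This contradicts Proposition \ref{prop:obstruction}.

Thus $\mathcal Z$ exists for every $C$. Taking $C=2$ shows that no sequence of representations of $\Lambda$ converges strongly.
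\end{proof}

\end{document}
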